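\documentclass[11pt, oneside]{article}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{\textbf{Theorem}}[section]
\newtheorem{lem}[thm]{\textbf{Lemma}}
\newtheorem{cor}[thm]{\textbf{Corollary}}
\newtheorem{pro}[thm]{\textbf{Proposition}}

\newtheorem*{ehc}{\textbf{Eisenbud--Harris Conjecture}}
\newtheorem*{mono}{\textbf{Monodromy Theorem}}
\newtheorem*{mac}{\textbf{Macaulay's Theorem}}
\newtheorem*{bgm}{\textbf{Bigatti--Geramita--Migliore Theorem (BGM)}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title{Beyond Castelnuovo's Lemma:\\ The Eisenbud--Harris Conjecture in High Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

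\maketitle

\section{Introduction}

Let $X\subseteq \Pj^n$ be a reduced, irreducible and nondegenerate complex
curve of degree $d$ and arithmetic genus $g$. For an integer $\alpha$ with
$0\leq \alpha\leq n-2$, write $d-1=m(n+\alpha-1)+\epsilon$, where
$0\leq\epsilon\leq n+\alpha-2$, and define
$$\pi_\alpha(d,n)=\binom{m}{2}(n+\alpha-1)+m(\epsilon+\alpha)
+\max\left\{0,\left\lfloor\frac{\epsilon+\alpha-n+2}{2}\right\rfloor\right\}.$$
Castelnuovo proved that $g\leq \pi_0(d,n)$. The numbers $\pi_\alpha(d,n)$
decrease with $\alpha$, and they are meant to mark the levels below this
maximum at which new kinds of curves can appear.

Describing the curves whose genus is large for their degree is the main task of
Castelnuovo theory. The expected answer, which goes back in part to Fano
\cite{fano}, was formulated in 1982 \cite[Chapter III]{harris} (see also
\cite{egh} \cite{petrakiev}).

\begin{ehc}
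Let $1\leq\alpha\leq n-2$. If $d\geq 2n+2\alpha-1$ and $g>\pi_\alpha(d,n)$,
then $X$ lies on a surface of degree at most $n+\alpha-2$.
\end{ehc}

The case $\alpha=1$ rests on Castelnuovo's Lemma, by which $2n+1$ or more points
in linearly general position in $\Pj^{n-1}$ that impose only $2n-1$ conditions
on quadrics lie on a rational normal curve. The case $\alpha=2$ rests on an
analogous lemma for elliptic normal curves \cite{fano} \cite{harris}, and
Petrakiev \cite{petrakiev} treated $\alpha=3$ by means of Gr\"obner bases.
Related results under stronger assumptions on $d$ are due to Ciliberto
\cite{ciliberto}. For general $\alpha$, Eisenbud and Harris obtained the
conclusion when $d$ is very large, namely $d\geq 2^{n+1}$ for $n\geq 8$, with
other explicit bounds for smaller $n$. We know of no earlier result that reaches
the degree $2n+2\alpha-1$ for unbounded $\alpha$.

In this paper, we prove the conjecture, with no further condition on the degree,
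whenever
\be\label{range} n\geq 18(2\alpha-1)^2.\ee
This is Corollary \ref{cor-curves}. Thus every $\alpha$ is settled in all
sufficiently high dimensions, and, in view of the theorem of Eisenbud and
Harris, only finitely many pairs $(d,n)$ remain for each $\alpha$. We do not
prove the conjecture in full: our argument says nothing when (\ref{range})
fails. The result is derived from Theorem \ref{main}, a statement about finite
sets of points which is given once the necessary language is in place.

The method comes from inverse additive theory. In Grynkiewicz's description
\cite{step} of the subsets of an abelian group with $|A+B|=|A|+|B|$, the
complement of $A+B$ is treated as a third set on the same footing as $A$ and
$B$. Any two of the three sets form, up to sign, a pair with the same excess over the
triangle inequality \cite[Proposition 2.4]{step}. One then passes to a more
tractable pair that shares a set with the triple, determines the structure of
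that one set, and transfers this structure to the other two. We follow the same
plan with spaces of functions on a hyperplane section of $X$ in place of sets.
Products replace sumsets, annihilators replace complements, and curves of small
degree replace arithmetic progressions. The cases in which $d$ is close to $2n$
are those in which the third space is small, and it is this small space whose
structure we are able to determine.

We should note several other debts. The duality of \cite{step} originates with
Vosper, and the word \emph{trio} is from \cite{trio}. For sets of points, the
passage to the annihilator is the Gale transform \cite{gale}. Inner projections
were already used by Fano, and the notion of symmetric position is adapted from
\cite{petrakiev}. Analogues of additive theorems were developed for codes in
\cite{mz} and for function fields in \cite{bcz} \cite{cz}. The use of
Pl\"unnecke's inequality to handle very dense sumsets in $\Z/p\Z$ is due to Serra
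and Z\'emor \cite{sz} (see also \cite{highdensity}).

\section{Preliminaries}

Throughout, $k$ is an algebraically closed field of characteristic zero, and
dimensions are taken over $k$ unless another field is indicated. Let $\Gamma$ be
a finite set. A \emph{code} on $\Gamma$ is a subspace of $k^\Gamma$, and its
elements are \emph{words}. The \emph{product} $AB$ of two codes is the span of
the pointwise products $fg$ with $f\in A$ and $g\in B$. We use $A^l$ for the
$l$-th power of $A$ and $A^\perp$ for the annihilator of $A$ under the form
$\sum_{\gamma}f(\gamma)g(\gamma)$. For $Z\subseteq \Gamma$, we let $A|_Z$ be the
restriction of $A$ to $Z$. The \emph{shortened} code $A(-Z)$ consists of the
words of $A$ that vanish on $Z$, regarded as a code on $\Gamma\setminus Z$.

A code $A$ of dimension $a$ is \emph{MDS} if each nonzero word has at most $a-1$
zeros. Equivalently, $\dim A|_Z=\min\{a,|Z|\}$ for all $Z$. Let $\ev_\gamma\in
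A^*$ denote evaluation at $\gamma$. If $A$ is MDS and $a\geq 2$, then the lines
$k\,\ev_\gamma$ form a set $\Gamma_A$ of $|\Gamma|$ points in linearly general
position in $\Pj(A^*)\cong\Pj^{a-1}$, and the Hilbert function of $\Gamma_A$ is
$h(l)=\dim A^l$. The set $\Gamma_A$ is in \emph{uniform position} if every $A^l$
is MDS. We write $\Delta h(l)=h(l)-h(l-1)$.

We call $\Gamma$ \emph{symmetric} if we are given a group $\Sigma$ that acts on
$k$ by field automorphisms and acts on $\Gamma$ so as to induce every
permutation. Then $\Sigma$ acts semilinearly on $k^\Gamma$ by $(\sigma
f)(\gamma)=\sigma(f(\sigma^{-1}\gamma))$. A code is \emph{invariant} if it is
mapped to itself by every $\sigma\in\Sigma$. Products and annihilators of
invariant codes are invariant. For $Z\subseteq\Gamma$, the elements of $\Sigma$
that fix each point of $Z$ make $\Gamma\setminus Z$ symmetric, and both $A(-Z)$
and $A|_{\Gamma\setminus Z}$ are then invariant whenever $A$ is. Note that
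\emph{every invariant code is MDS}. Indeed, $\dim A|_Z$ depends only on $|Z|$,
and it equals $a$ for some $Z$ of cardinality $a$.

A finite spanning set $\Gamma\subseteq\Pj^{n-1}(k)$ is in \emph{symmetric
position} if each of its permutations is induced by an automorphism of $k$
acting on coordinates. In this case the coordinate $x_1$ vanishes at no point of
$\Gamma$, since otherwise it would vanish at all of them. The functions
$x_i/x_1$ then span an invariant code $A$ of dimension $n$ with
$\Gamma_A=\Gamma$. Such sets arise from the following theorem of Harris
\cite[Chapter III, \S1]{acgh} \cite{galois}.

\begin{mono}
Let $X\subseteq\Pj^n$, with $n\geq 2$, be a reduced, irreducible and
nondegenerate complex curve of degree $d$. Let $k$ be an algebraic closure of
$\C(t_1,\ldots,t_n)$, and let $H$ be the generic hyperplane
$x_0=t_1x_1+\ldots+t_nx_n$. Then $X\cap H$ consists of $d$ points spanning $H$,
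and the Galois group of $k$ over $\C(t_1,\ldots,t_n)$ induces all permutations
of them.
\end{mono}

We also use Bertini's theorem, B\'ezout's theorem, and the general position
theorem \cite[Chapter III, \S1]{acgh}, by which a general hyperplane section of
an irreducible nondegenerate curve over $k$ is in linearly general position. Two
facts about Hilbert functions will be needed. The first is a special case of
\cite[Theorem 4.2.10]{bh}, applied to an Artinian reduction. The second is
contained in \cite[Theorems 3.6 and 4.7]{bgm}, and is trivial for points of
$\Pj^1$.

\begin{mac}
Let $h$ be the Hilbert function of a finite set of points in projective space,
and let $t\geq 1$. If $\Delta h(t)\leq t$, then $\Delta h(t+1)\leq\Delta h(t)$.
\end{mac}

\begin{bgm}
Let $h$ be the Hilbert function of a finite set of points in uniform position in
a projective space over $k$. If $\Delta h(t)=\Delta h(t+1)=s$ with $1\leq s\leq
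t$, then the points lie on a reduced, irreducible curve of degree $s$.
\end{bgm}

The next two propositions are known, and we include their short proofs. The
first is the analogue of the Cauchy--Davenport Theorem \cite{mz} \cite{ran}. The
second is the analogue of Pl\"unnecke's inequality \cite{lecouvey}, with the
proof of Petridis \cite{petridis}.

\begin{pro}\label{cd}
Let $U$ and $V$ be nonzero codes on $\Gamma$, of dimensions $u$ and $v$. If $U$
is MDS and the words of $V$ have no common zero, then $\dim
UV\geq\min\{|\Gamma|,u+v-1\}$.
\end{pro}

\begin{proof}
Choose $T\subseteq \Gamma$ with $|T|=v$ and $V|_T=k^T$, and choose
$T'\subseteq\Gamma\setminus T$ with $|T'|=\min\{u-1,|\Gamma|-v\}$. For each
$\gamma\in T$, some word of $U$ vanishes on $T'$ but not at $\gamma$, so $UV$
contains a word whose only nonzero value on $T\cup T'$ is at $\gamma$. Likewise,
for each $\gamma\in T'$, the code $UV$ contains a word whose only nonzero value
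on $T'$ is at $\gamma$. These $|T|+|T'|$ words are linearly independent.
\end{proof}

\begin{pro}\label{plunnecke}
Let $U$ and $C$ be nonzero codes, with $C$ MDS and $\dim UC\leq K\dim U$. Then
there is a nonzero subspace $U'\subseteq U$ such that $\dim U'C^j\leq K^j\dim
U'$ for all $j\geq 1$.
\end{pro}

\begin{proof}
Choose a nonzero $U'\subseteq U$ that minimizes $K'=\dim U'C/\dim U'$, so that
$K'\leq K$. We claim that $\dim U'VC\leq K'\dim U'V$ whenever $V$ is spanned by
words without zeros. This is trivial for $V=0$. Suppose it holds for $V_0$, let
$V=V_0+kg$ with $g$ a word without zeros, and let $U_0=\{f\in U'\mid fg\in
U'V_0\}$. Then $\dim U'V=\dim U'V_0+\dim U'-\dim U_0$. Since $U_0Cg\subseteq
U'V_0C\cap U'Cg$ and $\dim U_0C\geq K'\dim U_0$, we obtain
$$\dim U'VC\leq \dim U'V_0C+\dim U'C-\dim U_0C\leq K'\dim U'V,$$
as claimed. As $k$ is infinite, $C$ and its powers are spanned by words without
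zeros, and the proposition follows by taking $V=k\cdot 1,\,C,\,C^2,\ldots$ in turn.
\end{proof}

We end the section with the duality on which the paper is based. A \emph{trio}
on a symmetric set $\Gamma$ is a triple $(A,B,C)$ of nonzero invariant codes
such that
$$\sum_{\gamma\in\Gamma}f_1(\gamma)f_2(\gamma)f_3(\gamma)=0\quad
\mbox{ for all } f_1\in A,\ f_2\in B,\ f_3\in C.$$
The dimensions of $A$, $B$ and $C$ are always denoted $a$, $b$ and $c$, and the
\emph{excess} of the trio is $r=|\Gamma|-a-b-c$. If $A$ and $B$ are nonzero
invariant codes with $\dim AB=a+b+r<|\Gamma|$, then $(A,B,(AB)^\perp)$ is a trio
of excess $r$. The definition is symmetric in the three codes, and so the
following holds for any ordering of them.

\begin{pro}\label{dual}
Let $(A,B,C)$ be a trio on $\Gamma$ of excess $r$.

(i) We have $\dim AC\leq a+c+r$ and $r\geq -1$.

(ii) If $Z\subseteq\Gamma$ and $|Z|<a$, then $(A(-Z),B|_{\Gamma\setminus
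Z},C|_{\Gamma\setminus Z})$ is a trio on $\Gamma\setminus Z$, with dimensions
$a-|Z|$, $b$ and $c$, and with excess $r$.
\end{pro}

\begin{proof}
Since $AC\subseteq B^\perp$, we have $\dim AC\leq a+c+r<|\Gamma|$, and then
Proposition \ref{cd} gives $r\geq -1$. In (ii), the points of $Z$ contribute
nothing to the defining sums. The dimensions are as stated because the codes are
MDS and $|\Gamma\setminus Z|=(a-|Z|)+b+c+r\geq b+c$.
\end{proof}

\section{Dimension Versus Degree}

Once our codes have been realized as spaces of rational functions on a curve, we
will need to convert a bound on the dimension of a product into a bound on a
degree. The following theorem does this. It is a function field form, for
summands of different sizes, of Freiman's $3k-4$ Theorem (compare \cite{bcz}
\cite{cz}). The proof combines Castelnuovo's use of a hyperplane section with
the argument of Lev and Smeliansky \cite{ls} for integers. Products of subspaces
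of a field are defined as for codes.

\begin{thm}\label{degree}
Let $Y$ be a smooth, irreducible projective curve over $k$ with function field
$F$. Let $U,\,V\subseteq F$ be subspaces of dimensions $u>v\geq 2$, and suppose
that the ratios of elements of $V$ generate $F$. If $\dim UV\leq u+v+r$ with
$r\leq v-3$, then $U$ maps $Y$ birationally onto a curve of degree at most $u+r$
in $\Pj^{u-1}$.
\end{thm}

We first record a cruder estimate, which will be used again in Section 4.

\begin{pro}\label{rows}
Let $E$ be the function field of a curve over $k$, and let $V\subseteq E$ be a
subspace of finite dimension $v\geq 1$. Let $U$ be a finite-dimensional
$k$-subspace of a vector space over $E$, and suppose that the $E$-span of $U$
has dimension $\rho\geq 1$ over $E$. Then $\dim VU\geq \dim U+\rho(v-1)$.
\end{pro}

\begin{proof}
If $\rho=1$, we may assume $U\subseteq E$. The dimension of a subspace of $E$ is
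the number of orders of vanishing that its nonzero elements have at a fixed
point of the smooth model. Orders add under multiplication, so the bound follows
from the inequality $|P+Q|\geq |P|+|Q|-1$ for sets of integers. If $\rho>1$,
choose an $E$-basis of the span from among the elements of $U$, let $\lambda$ be
the last coordinate, and let $U_0=U\cap\ker\lambda$. Then $U_0$ spans a space of
dimension $\rho-1$ over $E$, and $\dim VU\geq\dim VU_0+\dim V\lambda(U)$. The
result follows by induction.
\end{proof}

We now prove Theorem \ref{degree}.

\begin{proof}
After scaling we may assume $1\in U$. Let $E$ be the field generated by $U$. If
$E\neq F$, then $V$ spans a space of dimension at least $2$ over $E$, because
its ratios generate $F$. Proposition \ref{rows}, with the roles of $U$ and $V$
exchanged, then gives $\dim UV\geq v+2(u-1)>u+v+r$, a contradiction. Hence both
$U$ and $V$ define birational maps. Regard them as base point free spaces of
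sections of line bundles $L$ and $M$, of degrees $\ell$ and $\mu$. We must show
that $\ell\leq u+r$.

Suppose $\ell\geq\mu$. Let $f\in U$ be general, with divisor $D$. By the general
position theorem, $D$ consists of $\ell$ distinct points and $U|_D$ is an MDS
code of dimension $u-1$. If a nonzero element of $V$ vanished on $D$, then we
would have $L\cong M$ and, under this identification, $f\in V$. This is
impossible for general $f$ because $u>v$. So $V|_D$ has dimension $v$, and its
words have no common zero. Since $fV$ is in the kernel of the restriction of
$UV$ to $D$, Proposition \ref{cd} yields
$$u+v+r\geq \dim UV\geq v+\min\{\ell,u+v-2\}.$$
As $r<v-2$, we conclude that $\ell\leq u+r$.

Suppose instead that $\ell<\mu$, and let $D$ be the divisor of a general element
of $V$. Now $U|_D$ has dimension $u$ because $\ell<\mu$, and the same argument
gives $u+v+r\geq u+\min\{\mu,u+v-2\}$. As $r<u-2$, we obtain $\ell<\mu\leq
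v+r<u+r$.
\end{proof}

\section{Beyond Castelnuovo's Lemma}

We can now state the main result. The third code is allowed to be very small,
and this is what produces the exact degree bound in the Eisenbud--Harris
Conjecture. Its hypothesis $c\geq r+3$ is the same as the one conjectured for
sumsets in $\Z/p\Z$ \cite{highdensity}.

\begin{thm}\label{main}
Let $(A,B,C)$ be a trio of excess $r$ on a symmetric set $\Gamma$. If
$$c\geq r+3\quad\mbox{ and }\quad a,\,b\geq 18(2r+3)^2,$$
then $\Gamma_A$ lies on an irreducible curve of degree at most $a+r$ in
$\Pj^{a-1}$.
\end{thm}

Taking $B=A$ and $C=(A^2)^\perp$ gives the following extension of Castelnuovo's
Lemma, since in this case $r\leq\alpha-2$ and $c\geq\alpha+1$.

\begin{cor}\label{cor-points}
Let $\alpha\geq 1$ and $n\geq 18(2\alpha-1)^2$. If a set of at least
$2n+2\alpha-1$ points in symmetric position in $\Pj^{n-1}$ imposes at most
$2n+\alpha-2$ conditions on quadrics, then it lies on an irreducible curve of
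degree at most $n+\alpha-2$.
\end{cor}

To bound the genus we must control the Hilbert function in every degree, and for
this we use Theorem \ref{main} with $B$ an arbitrary power of $A$. The passage
from a hyperplane section to a surface is the classical one \cite{harris}.

\begin{cor}\label{cor-curves}
Let $\alpha\geq 1$ and $n\geq 18(2\alpha-1)^2$. Let $X\subseteq\Pj^n$ be a
reduced, irreducible and nondegenerate complex curve of degree $d\geq
2n+2\alpha-1$ and arithmetic genus $g>\pi_\alpha(d,n)$. Then $X$ lies on an
irreducible surface of degree at most $n+\alpha-2$.
\end{cor}

\begin{proof}
We use induction on $\alpha$. Suppose first that $X$ is not linearly normal.
Then $X$ is the isomorphic projection of a nondegenerate curve
$X'\subseteq\Pj^{n+1}$ of degree $d$ from a point outside $X'$. The integers $m$
and $\epsilon$ are the same for $(n+1,\alpha-1)$ as for $(n,\alpha)$, so
$g>\pi_\alpha(d,n)\geq\pi_{\alpha-1}(d,n+1)$. If $\alpha=1$, this contradicts
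Castelnuovo's bound. If $\alpha>1$, then by induction $X'$ lies on an
irreducible surface of degree at most $n+\alpha-2$. The closure of its
projection is irreducible, contains $X$, and has degree at most $n+\alpha-2<d$.
It is therefore a surface, and we are done. So we may assume that $X$ is
linearly normal.

Let $k$ and $H$ be as in the Monodromy Theorem, let $\Gamma=X\cap H$, and let
$A$ be the invariant code of dimension $n$ with $\Gamma_A=\Gamma$. Put
$h(l)=\dim A^l$ and $e_l=d-h(l)$. If $h_X$ is the Hilbert function of $X$, then
$h_X(l)-h_X(l-1)\geq h(l)$ for all $l\geq 1$, while $h_X(l)=ld+1-g$ for large
$l$. Hence
\be\label{genus} g\leq\sum_{l\geq 1}e_l.\ee

Suppose that $\Gamma$ lies on no irreducible curve of degree at most
$n+\alpha-2$. If $l\geq 1$ and $e_{l+1}>0$, then $(A,A^l,(A^{l+1})^\perp)$ is a
trio with $a=n$, $b\geq n$, $c=e_{l+1}$ and $r=e_l-e_{l+1}-n$. By Theorem
\ref{main}, we cannot have both $r\leq\alpha-2$ and $r\leq c-3$. Writing
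$q=n+\alpha-1$, we conclude that, for every $l\geq 1$,
$$e_{l+1}\leq\Psi(e_l),\quad\mbox{ where }\quad
\Psi(e)=\max\left\{0,\ e-q,\ \left\lfloor\frac{e-q+\alpha+1}{2}\right\rfloor\right\}.$$
The function $\Psi$ is nondecreasing, and $\Psi(e)=e-q$ when $e-q\geq\alpha$.
Since $e_1=d-n=(m-1)q+\epsilon+\alpha$, it follows that $e_l\leq
(m-l)q+\epsilon+\alpha$ for $1\leq l\leq m$. Next, $\epsilon+\alpha-q<\alpha$, so
$$e_{m+1}\leq\Psi(\epsilon+\alpha)=
\max\left\{0,\left\lfloor\frac{\epsilon+\alpha-n+2}{2}\right\rfloor\right\}\leq\alpha.$$
Finally $\Psi(\alpha)=0$, so $e_l=0$ for $l\geq m+2$. Thus (\ref{genus}) gives
$g\leq\pi_\alpha(d,n)$, a contradiction. Hence $\Gamma$ lies on an irreducible
curve $W\subseteq H$ of degree at most $n+\alpha-2$.

Since $d>2\deg W$, every quadric of $H$ through $\Gamma$ contains $W$. Since $X$
is linearly normal, we have $H^1(\mathcal{I}_X(1))=0$, and so these quadrics are
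exactly the restrictions to $H$ of the quadrics through $X$. Consequently
$W\subseteq S\cap H$ for some irreducible component $S$, defined over $\C$, of
the intersection of the quadrics through $X$. The hyperplane $H$ contains no
point defined over $\C$, so $\dim S\geq 2$. By Bertini's theorem, $S\cap H$ is
irreducible, of dimension $\dim S-1$ and of degree $\deg S$. It spans $H$, and
the number of conditions it imposes on quadrics is at most
$$h(2)\leq 2\deg W+1\leq 2n+2\alpha-3<3n-3.$$
However, an irreducible nondegenerate variety of dimension at least two in
$\Pj^{n-1}$ imposes at least $n+(n-1)+(n-2)$ conditions on quadrics, as one sees
by taking two general hyperplane sections. Therefore $S$ is a surface, $S\cap
H=W$, and $\deg S\leq n+\alpha-2$. The intersection $S\cap X$ is defined over
$\C$ and contains the points of $\Gamma$, which are not. So it is infinite, and
$X\subseteq S$.
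\end{proof}

The proof of Theorem \ref{main} depends on three lemmas. The first two concern a
trio in which $C$ has been made as small as our hypotheses allow. Thus we set
$\kappa=2r+3\geq 1$ and assume
\be\label{reduced} c=r+3\quad\mbox{ and }\quad a,\,b\geq 18\kappa^2,\ee
so that $c+r=\kappa$ and $|\Gamma|=a+b+\kappa$. The first lemma determines the
structure of $C$ alone. Multiplication by $C$ barely enlarges $A$, and the large
dimension of $B$ leaves room to iterate this many times.

\begin{lem}\label{link}
If $(A,B,C)$ is a trio on $\Gamma$ satisfying (\ref{reduced}), then $\Gamma_C$
lies on an irreducible curve $Y\subseteq\Pj(C^*)$ of degree at most $6\kappa$.
\end{lem}

\begin{proof}
Choose $Z\subseteq\Gamma$ with $|Z|=a-6\kappa^2$, and let $U=A(-Z)$ and
$C_0=C|_{\Gamma\setminus Z}$. By Proposition \ref{dual}, we have $\dim
U=6\kappa^2$ and $\dim UC_0\leq 6\kappa^2+\kappa$. Proposition \ref{plunnecke}
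provides a nonzero word $f\in U$ with
$$\dim fC_0^{6\kappa}\leq\left(1+\frac{1}{6\kappa}\right)^{6\kappa}6\kappa^2<17\kappa^2.$$
Let $h(l)=\dim C^l$, and let $T\subseteq \Gamma\setminus Z$ be the support of
$f$. Since $U$ is MDS, we have $|T|\geq b+\kappa+1>17\kappa^2$. Since
$C^{6\kappa}$ is MDS, we have $\dim fC_0^{6\kappa}=\min\{h(6\kappa),|T|\}$. Hence
$h(6\kappa)<17\kappa^2$.

If $\Delta h(t)\geq t+1$ held for all $1\leq t\leq 6\kappa$, then we would have
$h(6\kappa)\geq\binom{6\kappa+2}{2}>18\kappa^2$. So $\Delta h(t_0)\leq t_0$ for
some $1\leq t_0\leq 6\kappa$. By Macaulay's Theorem, $\Delta h$ is nonincreasing
from $t_0$ onwards. If it decreased strictly until it reached zero, then
$$|\Gamma|\leq h(t_0)+\binom{t_0}{2}<35\kappa^2,$$
contrary to (\ref{reduced}). Therefore $\Delta h(t)=\Delta h(t+1)=s$ for some
$t\geq t_0$ and some $s$ with $1\leq s\leq t_0$. The set $\Gamma_C$ is in
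uniform position, so BGM completes the proof.
\end{proof}

The second lemma transfers this structure from $C$ to $A$. We would like to
extend the words of $A$ to rational functions on $Y$ that satisfy all the linear
relations holding in $AC$. B\'ezout's theorem can do this only for small
subcodes of $A$. However, the excess is so small that the relations of the small
subcodes generate all the others.

\begin{lem}\label{transfer}
If $(A,B,C)$ is a trio on $\Gamma$ satisfying (\ref{reduced}), then $\Gamma_A$
lies on an irreducible curve of degree at most $a+r$.
\end{lem}

\begin{proof}
Let $Y$ be the curve given by Lemma \ref{link}, and let $F$ be its function
field. Fix a nonzero $g_0\in C$, and define $\eta:C\rightarrow F$ by
$\eta(g)=(g/g_0)|_Y$. Thus $\eta$ is the generic point of $Y$. It is injective,
since $\Gamma_C$ spans $\Pj(C^*)$, and its image generates $F$.

For a subspace $U\subseteq A$, let $K_U$ be the kernel of the multiplication map
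$U\otimes C\rightarrow k^\Gamma$. For a point $y$ of $Y$ with coordinates in a
field $k'$ (equal to $k$ or $F$), let
$$N_U(y)=\{\lambda\in \mathrm{Hom}_k(U,k')\mid (\lambda\otimes y)(K_U)=0\}.$$
This is the kernel of a matrix $M_U(y)$ that has $\dim U$ columns and whose
entries are linear forms in $y$. For $\gamma\in\Gamma$, we write $N_U(\gamma)$
for this space at the corresponding point of $\Gamma_C$. Note that
$\ev_\gamma\in N_U(\gamma)$. Note also that $\dim N_U(\sigma\gamma)=\dim
N_U(\gamma)$ for every $\sigma\in\Sigma$ with $\sigma U=U$.

Choose distinct points $z_1,\ldots,z_a\in\Gamma$, and let $\Gamma_0$ consist of
the other $b+\kappa$ points. Let $f_1,\ldots,f_a$ be the basis of $A$ with
$f_i(z_j)=\delta_{ij}$. As $A$ is MDS, no $f_i$ has a zero in $\Gamma_0$. For
$I\subseteq\{1,\ldots,a\}$, let $A_I$ be the span of the $f_i$ with $i\in I$,
and let $w(I)=\dim A_IC$. If $j\notin I$, then $A_IC$ vanishes at $z_j$ while
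$f_jC$ does not, so $w(I\cup\{j\})\geq w(I)+1$. Together with Proposition
\ref{dual}(i), this shows that
\be\label{wbound} w(I)-|I|\leq\dim AC-a\leq\kappa=2c-3\quad\mbox{ for all }I.\ee

\emph{Step 1: If $U=A_I$ with $1\leq|I|\leq r+3$, then $N_U(\eta)$ is a line
over $F$ spanned by an injective map, and $N_U(\gamma)=k\,\ev_\gamma$ for every
$\gamma\in\Gamma_0$.}

Let $u=|I|$ and $\rho=\dim_F N_U(\eta)$. The rank of $M_U(y)$ is at most
$u-\rho$ at every point of $Y$. Equality holds outside the zeros of some minor,
which is a form of degree at most $u$ that does not vanish on $Y$. Such a form has
at most $6\kappa(r+3)\leq 12\kappa^2<|\Gamma_0|$ zeros on $Y$. Hence $\dim
N_U(\gamma)=\rho$ for some $\gamma\in\Gamma_0$. The elements of $\Sigma$ that
fix every $z_i$ preserve $U$ and permute $\Gamma_0$ transitively, so $\dim
N_U(\gamma)=\rho$ for all $\gamma\in\Gamma_0$. In particular, $\rho\geq 1$.

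A basis of $N_U(\eta)$ defines a $k$-linear map $\theta:U\rightarrow F^\rho$
whose image spans $F^\rho$ over $F$. Suppose $\theta(f)=0$. Then adjoining $f$
to $M_U(\eta)$ as a new row leaves the rank equal to $u-\rho$. Since rank cannot
increase under specialization, $f$ lies in the row space of $M_U(\gamma)$ for
each $\gamma\in\Gamma_0$, and hence $f(\gamma)=0$. Thus $f$ has at least
$(a-u)+|\Gamma_0|\geq a$ zeros, which forces $f=0$. So $\theta$ is injective.

The map $f\otimes g\mapsto\eta(g)\theta(f)$ vanishes on $K_U$. Consequently, by
Proposition \ref{rows},
$$w(I)\geq\dim\eta(C)\theta(U)\geq u+\rho(c-1).$$
Comparing with (\ref{wbound}) gives $\rho=1$, and Step 1 follows.

\emph{Step 2: The space $N_A(\eta)$ is a line over $F$, and
$N_A(\gamma)=k\,\ev_\gamma$ for every $\gamma\in\Gamma$.}

Begin with $I=\{1\}$, for which $w(I)-|I|=c-1=r+2$. For as long as possible,
adjoin an index that increases $w(I)$ by at least $2$. In view of (\ref{wbound}),
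this can be done at most $r+1$ times. We arrive at a nonempty set $I$ with
$|I|\leq r+2$ such that $w(I\cup\{j\})=w(I)+1$ for all $j\notin I$. Write
$U=A_I$ and $U_j=A_{I\cup\{j\}}$.

In the quotient of $A\otimes C$ by $\sum_{j\notin I}K_{U_j}$, the image of
$U\otimes C$ has dimension at most $w(I)$, and each $U_j\otimes C$ adds at most
one further dimension. So this quotient has dimension at most $w(I)+a-|I|$,
which is at most $\dim AC$ by (\ref{wbound}). Therefore
$$K_A=\sum_{j\notin I}K_{U_j}.$$
It follows that $\lambda\in N_A(y)$ if and only if $\lambda|_{U_j}\in
N_{U_j}(y)$ for all $j\notin I$.

Let $y$ be either $\eta$ or a point of $\Gamma_0$. By Step 1, each $N_{U_j}(y)$
is a line, and restriction maps it isomorphically onto the line $N_U(y)$. Hence
every element of $N_U(y)$ extends uniquely to an element of $N_A(y)$, and
$N_A(y)$ is a line. As $A$ is invariant under all of $\Sigma$, we get $\dim
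N_A(\gamma)=1$ for every $\gamma\in\Gamma$, which completes Step 2.

Now let $\lambda:A\rightarrow F$ span $N_A(\eta)$. It defines a morphism
$\varphi$ from the normalization of $Y$ to $\Pj(A^*)$. The equations defining
$N_A$ hold generically and hence everywhere, so $\varphi$ sends any point lying
over $y\in Y$ to a line in $N_A(y)$. By Step 2, the image of $\varphi$ contains
$\Gamma_A$. In particular the image spans $\Pj(A^*)$, and $\lambda$ is
injective. Since $\lambda\otimes\eta$ vanishes on $K_A$, we have
$$\dim\lambda(A)\eta(C)\leq\dim AC\leq a+c+r.$$
As $a>c=r+3$, Theorem \ref{degree} applied to $\lambda(A)$ and $\eta(C)$ shows
that the image of $\varphi$ is a curve of degree at most $a+r$.
\end{proof}

Shortening $C$ discards some of the points. The last lemma, which shows that a
curve of small degree is determined by a moderate number of its points, will let
us recover them.

\begin{lem}\label{unique}
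Let $e\geq 1$ and $a\geq e+3$, and let $W,\,W'\subseteq\Pj^{a-1}$ be irreducible
curves of degree at most $a-1+e$. If $W\cap W'$ contains a set of more than
$a+(2e+2)^2$ points in linearly general position, then $W=W'$.
\end{lem}

\begin{proof}
Take $a$ of the points as the coordinate points. For $I\subseteq\{1,\ldots,a\}$
with $|I|\geq 2$, let $W_I$ and $W'_I$ be the closures of the projections of $W$
and $W'$ to the coordinates $x_i$ with $i\in I$. These curves are nondegenerate,
and so have degree at least $|I|-1$. The center of projection contains $a-|I|$
points of $W$. Hence the degree of $W_I$, multiplied by the degree of the map
from $W$ to $W_I$, is at most $|I|-1+e$. The same holds for $W'$.

By general position, the remaining common points have distinct projections.
Thus, if $|I|\leq e+3$, then $W_I$ and $W'_I$ have degree at most $2e+2$ and
share more than $(2e+2)^2$ points, so $W_I=W'_I$. Fix $I=\{1,\ldots,e+2\}$.
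Since $2(|I|-1)>|I|-1+e$, both $W$ and $W'$ map birationally onto $W_I$. For
each $j\notin I$, the equality $W_{I\cup\{j\}}=W'_{I\cup\{j\}}$ shows that
$x_j/x_1$ is the same rational function on $W_I$, whether it is computed from
$W$ or from $W'$. Therefore $W=W'$.
\end{proof}

It remains to assemble the proof of Theorem \ref{main}. We shorten $C$ until its
dimension is $r+3$, which changes neither the excess nor the dimensions of $A$
and $B$. Lemmas \ref{link} and \ref{transfer} then place the surviving points on
a curve, and symmetry, together with Lemma \ref{unique}, places the others there
as well.

\begin{proof}
Choose $Z\subseteq\Gamma$ with $|Z|=c-(r+3)$, and let $\Gamma'=\Gamma\setminus
Z$. By Proposition \ref{dual}, the triple $(A|_{\Gamma'},B|_{\Gamma'},C(-Z))$ is
a trio of excess $r$ that satisfies (\ref{reduced}), and restriction identifies
$A$ with $A|_{\Gamma'}$. We identify $\Gamma$ with $\Gamma_A$. By Lemma
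\ref{transfer}, there is an irreducible curve $W\subseteq\Pj(A^*)$ of degree at
most $a+r$ that contains $\Gamma'$.

Let $\gamma\in Z$, and choose $\sigma\in\Sigma$ acting on $\Gamma$ as the
transposition of $\gamma$ with a point of $\Gamma'$. The semilinear action of
$\sigma$ on $A^*$ carries $W$ to an irreducible curve $\sigma W$ of the same
degree. This curve contains $\gamma$ and all but at most one of the points of
$\Gamma'$. So $W$ and $\sigma W$ share at least $a+b+\kappa-1\geq a+18\kappa^2$
points of $\Gamma$. Put $e=r+2$. Then $e\geq 1$, $a\geq e+3$, and
$(2e+2)^2=(\kappa+3)^2<18\kappa^2$. Lemma \ref{unique} gives $\sigma W=W$, and
hence $\gamma\in W$. Thus $\Gamma_A\subseteq W$, and the proof is complete.
\end{proof}

\end{document}
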